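\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}_\gamma}\def\cT{\mathcal{T}}\def\cZ{\mathcal{Z}}
\def\bC{\mathbb{C}}\def\bZ{\mathbb{Z}}\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}\def\bP{\mathbb{P}}
\def\vA{\mathbf{A}}\def\vB{\mathbf{B}}\def\vC{\mathbf{C}}
\def\vY{\mathbf{Y}}\def\vZ{\mathbf{Z}}
\def\va{\mathbf{a}}\def\vb{\mathbf{b}}\def\vy{\mathbf{y}}
\def\ffi{\varphi}\def\eps{\varepsilon}\def\Tr{\mathrm{Tr}\,}
\def\loc{\mathrm{loc}}\def\sa{\mathrm{sa}}

\begin{document}

\centerline{\huge\bf Free energy density as a complete}
\bigskip
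\centerline{\huge\bf invariant of quantum spin systems}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the free energy density determines a translation-invariant
Hamiltonian of finite range up to a translation-invariant local automorphism
and an arbitrarily small error per site. More generally, the distance between
the orbits of two finite families of local observables equals a natural
distance between their free energy densities. This holds in every dimension
and needs no auxiliary spins. In the same sense, any finite family of local
observables can be simultaneously diagonalized. The method also proves the
conjecture of Hiai, Mosonyi, Ohno and Petz on the two free energy densities of
a Gibbs state of a spin chain, and extends it to finitely correlated states.
\end{abstract}

\section{Introduction}

A quantum spin system on $\bZ^\nu$ is described by the $C^*$-algebra
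$\cA:=\bigotimes_{x\in\bZ^\nu}M_d(\bC)$, $d\ge2$, with its local subalgebras
$\cA_X$, their union $\cA_\loc$ and the translations $\gamma_x$. An observable
$A\in\cA_X^\sa$, with $X$ finite, generates the extensive observables
$A_\Lambda:=\sum_{x+X\subset\Lambda}\gamma_x(A)$. Up to boundary terms, these
are the local Hamiltonians of a general translation-invariant interaction of
finite range. Their {\it size per site} and their {\it free energy density}
(or {\it pressure}) are
\begin{align}
\|A\|_\gamma&:=\lim_\Lambda\frac{\|A_\Lambda\|}{|\Lambda|}
=\max\{|\omega(A)|:\omega\in\cS\},\label{F-1.1}\\
P(A)&:=\lim_\Lambda\frac1{|\Lambda|}\log\Tr e^{-A_\Lambda}
=\max\{s(\omega)-\omega(A):\omega\in\cS\}.\label{F-1.2}
\end{align}
Here $\Lambda$ runs through growing cubes, $\cS$ is the set of
translation-invariant states and $s$ is the mean entropy, see \cite{BR,Is}.

Let $\cG$ be the group of automorphisms of $\cA$ which commute with all
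translations and map $\cA_\loc$ onto itself. We call them {\it local
automorphisms}; they are the reversible quantum cellular automata of
\cite{SW}. They preserve the free energy density, and our main subject is the
converse. For $k$-tuples $\vA=(A_1,\dots,A_k)$ and $\vB=(B_1,\dots,B_k)$ in
$\cA_\loc^\sa$ we will prove (Theorem \ref{T-5.3}) that
\begin{equation}\label{F-1.3}
\inf_{\alpha\in\cG}\,\max_i\|\alpha(B_i)-A_i\|_\gamma
=\sup_{t\in\bR^k\setminus\{0\}}
\frac{|P(t\cdot\vB)-P(t\cdot\vA)|}{|t_1|+\dots+|t_k|}\,.
\end{equation}
This is a thermodynamic counterpart of Weyl's formula for the distance between
the unitary orbits of two Hermitian matrices, but no commutativity within the
tuples is assumed. For $k=1$ it implies that two Hamiltonians are approximately
conjugate exactly when their pressures agree at all real inverse temperatures.
In terms of states, it implies that every affine homeomorphism of $\cS$ which
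preserves the mean entropy is a limit of local automorphisms.

We will also prove (Theorem \ref{T-3.4}) that, for any $\vA$ and $\eps>0$,
there are $\alpha\in\cG$ and {\it diagonal} local observables $D_i$ with
\begin{equation}\label{F-1.4}
\|\alpha(A_i)-D_i\|_\gamma<\eps,\qquad 1\le i\le k\,.
\end{equation}
The closest earlier result is the theorem of Ogata \cite{Og2} on von Neumann's
problem of macroscopic observables: the averages $(A_i)_\Lambda/|\Lambda|$ are
asymptotically close to commuting matrices (see \cite{He} for a constructive
version). Those matrices depend on $\Lambda$ and need not have any locality.
By \eqref{F-1.4} they can be taken to be averages of fixed local observables,
all of whose translates commute. Entropy is also known to govern the
conversion of individual ergodic states by thermal operations \cite{FS}, and a
related result for independent copies, uniform over a class of states, is in
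\cite{BW}. In \eqref{F-1.3} one automorphism has to serve all states at once.

Our starting point was the work of Hiai, Mosonyi, Ohno and Petz \cite{HMOP} on
mean field perturbations, which continued \cite{PRV} and was extended in
\cite{DMNR}. For a state $\ffi$ of a spin chain, whose restriction $\ffi_n$ to
$[1,n]$ has density $D(\ffi_n)$, they compared the two free energy densities
\begin{align}
p_\ffi(A)&:=\lim_{n\to\infty}\frac1n\log
\Tr\exp\bigl(\log D(\ffi_n)-A_{[1,n]}\bigr),\label{F-1.5}\\
\tilde p_\ffi(A)&:=\lim_{n\to\infty}\frac1n\log
\ffi\bigl(e^{-A_{[1,n]}}\bigr).\label{F-1.6}
\end{align}
For a Gibbs state the first is dual to the mean relative entropy, while the
second governs the large deviations of measured values \cite{LR,HMO,Og1}. They
proved that $p_\ffi$ is the lower semicontinuous convex envelope of
$\tilde p_\ffi$ when $\ffi$ is a locally faithful quantum Markov state, and
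conjectured this for all Gibbs states of finite range. They also left open the
variational expression of $p_\ffi$ for finitely correlated states. We settle
both questions in Section 6.

If invariance under a coarse sublattice were enough, one could cut the lattice
into cubes, and \eqref{F-1.4} would follow from \cite{Og2}. A
translation-invariant operation has to read the position of the cubes from the
system itself. This reading must disturb no state much, and on some states it
must fail. We use markers in the spirit of symbolic dynamics \cite{Kr,BLR};
compare also the approximate Rokhlin towers of \cite{Ki}. The main new tool is
a marker construction which is gentle uniformly on $\cS$, and which fails only
where the state is classical for the underlying measurement. Finitely many
measurements in different bases then take care of all states.

Section 2 fixes the notation and proves two results on matrices. Markers are
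constructed in Section 3, where \eqref{F-1.4} is obtained. Section 4 provides
measurements which read only a small fraction of the spins. They are used in
Section 5 to prove \eqref{F-1.3}, and in Section 6 to compare \eqref{F-1.5}
with \eqref{F-1.6}. Section 7 comments on the scope of the results.

\section{Preliminaries}

Distances in $\bZ^\nu$ are taken in the maximum norm, and $Q_r:=[-r,r]^\nu$.
A {\it tuple} is a $k$-tuple of self-adjoint operators, with $k$ fixed. The
norm of a tuple, or of a vector of expectations or eigenvalues, is the maximum
over its components. For the dual variable $t\in\bR^k$ we put
$|t|:=\sum_i|t_i|$.

We use the following standard facts \cite{BR,Is}. If $A\in\cA_\loc^\sa$ and
$\omega(A)\le0$ on $\cS$, then $A_\Lambda\le o(|\Lambda|)$. For a local tuple
$\vA$, the finite volume pressure of $t\cdot\vA$ differs from $P(t\cdot\vA)$
by at most $o(1)|t|$. The tracial state $\tau$ is the only maximizer of $s$,
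so $t\mapsto P(t\cdot\vA)$ is differentiable at $0$ with gradient
$-\tau(\vA)$. The ergodic decomposition of $\omega\in\cS$ is written as
$\omega=\int\psi\,d\mu_\omega(\psi)$.

If $\alpha\in\cG$, then $\alpha(\cA_\Lambda)$ is a tensor factor of
$\cA_{\Lambda+Q_r}$ for a fixed $r$, and the complementary factor has
dimension $e^{o(|\Lambda|)}$. Hence $\alpha$ preserves $s$, as well as $P$ and
$\|\cdot\|_\gamma$.

For tuples $\va^1,\dots,\va^n$ on finite-dimensional spaces
$\cH_1,\dots,\cH_n$, let $\bar\va:=n^{-1}\sum_j\va^j$, acting on
$\bigotimes_j\cH_j$. We need Ogata's theorem for such means uniformly in the
dimensions. The proof uses the absorption idea of \cite{EGLP,Og2}.

\begin{lemma}\label{L-2.1}
For every $\eps>0$ there is an $n_0=n_0(k,\eps)$ such that, if $n\ge n_0$ and
all $\|\va^j\|\le1$, then $\bar\va$ is within $\eps$ of a commuting tuple.
\end{lemma}

\begin{proof}
Write $\va\sim\vb$ if $\|W\va W^*-\vb\|=O(\eps)$ for a unitary $W$, with an
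absolute implied constant. It is enough to find a commuting tuple
$\sim\bar\va$. Fix an integer $J\ge1/\eps$. After discarding fewer than $J$
factors, split the factors into $J$ groups of the same size $N$. Below, $o(1)$
refers to $N\to\infty$.

Let $\vb^l$ be the mean over the $l$th group minus its normalized trace. Its
components have norm at most $2$, commutators of norm at most $2/N$, and
squares of normalized trace at most $1/N$. Decompose the space of the group as
$\cQ_l\oplus\cT_l$, where $\cT_l$ is the spectral subspace of
$\sum_i(b_i^l)^2$ for $[0,N^{-1/2}]$. Then $\dim\cQ_l=o(\dim\cT_l)$, and with
an error $o(1)$ we may replace $\vb^l$ by its compression to $\cQ_l$.

Let $\Gamma$ be a finite Euclidean $\eps$-net in $[-2,2]^k$. For $x\in\Gamma$
put $R_x:=\sum_i(b_i^l-x_i)^2$ on $\cQ_l$. Let
$\cK_l\subset\cQ_l\otimes\bC^\Gamma$ be the direct sum over $x$ of the spectral
subspaces of $R_x$ for $[0,4\eps^2]$, and let $\vy^l$ be the commuting tuple
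on $\cK_l$ which equals $x$ on the $x$th summand. Thus
\begin{equation}\label{F-2.1}
\|(\vb^l\otimes1)|_{\cK_l}-\vy^l\|\le2\eps\,.
\end{equation}
Take a continuous real function $g$ equal to $1$ on $[0,\eps^2]$ and to $0$ on
$[4\eps^2,\infty)$, and put $G:=\sum_xg(R_x)^2$. For commuting components one
has $G\ge1$. Asymptotically commuting sequences of matrices commute modulo
null sequences, so $G\ge1/2$ for large $N$, and $g(R_x)G^{-1/2}$ commutes with
$\vb^l$ up to $o(1)$. Therefore $V_l:=(g(R_x)G^{-1/2})_x$ is an isometry of
$\cQ_l$ into $\cK_l$ with
\begin{equation}\label{F-2.2}
\|\vy^lV_l-V_l\vb^l\|\le3\eps\,.
\end{equation}

With subscripts $S\subset\{1,\dots,J\}$ denoting tensor products, set
$$
\cH:=\bigoplus_S\cQ_S\otimes\cT_{S^c},\qquad
\cK:=\bigoplus_{S\ne\emptyset}\cK_S\otimes\cT_{S^c}\,.
$$
For $0\le p\le J$ let $S_p$ be $S$ with its $p$ smallest elements removed
(empty if $p\ge|S|$). Define $\vA^p$ on $\cH$ and $\vY^p$ on $\cK$ to be
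$J^{-1}\sum_{l\in S_p}\vb^l$ and $J^{-1}\sum_{l\in S_p}\vy^l$ on the summand
$S$. The tuple to be approximated is $\vA^0$. We have $\vA^J=0$ and
$\|\vA^p-\vA^{p-1}\|\le2\eps$.

For $p\ge1$ and $S\ne\emptyset$ the space $\cK_S\otimes\cT_{S^c}$ is contained
in $\cQ_{S_p}\otimes\mathcal N_{p,S}$, where
$$
\mathcal N_{p,S}:=(\bC^\Gamma)^{\otimes S_p}\otimes
\cK_{S\setminus S_p}\otimes\cT_{S^c}\,.
$$
Since $S_p\ne S$, we have $\dim\mathcal N_{p,S}=o(\dim\cT_{S_p^c})$. So for
large $N$ the spaces $\mathcal N_{p,S}$ with the same $S_p$ can be embedded as
mutually orthogonal subspaces of $\cT_{S_p^c}$. This embeds $\cK^{\oplus J}$
into $\cH$. By \eqref{F-2.1} the image is invariant up to $2\eps$ under each
of $\vA^0,\dots,\vA^J$, and on it $\vA^0$ is within $2\eps$ of
$\bigoplus_{p=1}^J\vY^p$.

Let $\cH'$ consist of the vectors orthogonal to this image and to the summand
$S=\emptyset$, and let $\vC^p$ be the compression of $\vA^p$ to $\cH'$. By
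\eqref{F-2.2}, the tensor products of the $V_l$ give an isometry $\cH'\to\cK$
which intertwines $\vC^p$ and $\vY^p$ up to $5\eps$. Hence
$\vY^p\sim\vC^p\oplus\vZ^p$ for some tuple $\vZ^p$. Since $\vC^J=0$ and
$\|\vC^p-\vC^{p-1}\|\le2\eps$, we get
\begin{align*}
\vA^0&\sim\vC^0\oplus\bigoplus_{p=1}^J\vY^p\oplus0
\sim\vC^0\oplus\bigoplus_{p=1}^J(\vC^p\oplus\vZ^p)\oplus0\\
&\sim\bigoplus_{p=1}^J(\vC^{p-1}\oplus\vZ^p)\oplus0
\sim\bigoplus_{p=1}^J\vY^p\oplus0\,,
\end{align*}
and the last tuple commutes.
\end{proof}

\begin{lemma}\label{L-2.2}
For every $\eps>0$ there is an $n_1=n_1(k,\eps)$ with the following property.
Let $n\ge n_1$, and let $\va^j,\vb^j$ be tuples of norm at most $1$ on $\cH_j$
such that
$$
\bigl|\log\Tr e^{-t\cdot\va^j}-\log\Tr e^{-t\cdot\vb^j}\bigr|\le\eta|t|\,,
\qquad t\in\bR^k,\ 1\le j\le n\,.
$$
Then $\|W\bar\vb W^*-\bar\va\|\le\eta+\eps$ for some unitary $W$.
\end{lemma}

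\begin{proof}
Let $\eps<1$; an error $\eta+O(\eps)$ is enough. Form $J$ groups of equal size
as before, where $J$ is large in terms of $k$ and $\eps$. By Lemma
\ref{L-2.1} replace the group means by commuting tuples within $\eps$. Joint
eigenvalues of $\bar\va$ and $\bar\vb$, drawn uniformly with multiplicity, are
now random vectors $\xi$ and $\xi'$. Each is a mean of $J$ independent vectors
in $[-2,2]^k$. Their logarithmic moment generating functions differ by at most
$\eta'|t|$, where $\eta':=\eta+2\eps$. In particular
$\|\bE\xi-\bE\xi'\|\le\eta'$. Let $I$ and $I'$ be the Legendre transforms. The
transform of a sum is the infimal convolution, so for every $x$ there is an
$x'$ with $\|x-x'\|\le\eta'$ and $I'(x')\le I(x)$.

Partition $[-2,2]^k$ into $G$ boxes of side at most $\eps$. Call a box
{\it outer} if its distance from $\bE\xi$ is at least $\eps$. Let $T$ be an
outer box containing an eigenvalue, and let $x$ minimize $I$ on its closure.
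The inequalities of Chernoff and Hoeffding give
$$
\bP(\xi\in T)\le e^{-I(x)},\qquad I(x)\ge J\eps^2/8\,.
$$
The point $x'':=(1-\eps)x'+\eps\bE\xi'$ satisfies $I'(x'')\le(1-\eps)I(x)$.
Now $I'(x'')$ is the least relative entropy of a measure under which $\xi'$
has mean $x''$, and it is attained by a product measure. This measure gives
the event $E:=\{\|\xi'-x''\|\le\eps\}$ probability at least $1-\eps/2$, by
Chebyshev's inequality. Monotonicity of relative entropy gives, for large $J$,
$$
-\log\bP(E)\le\frac{(1-\eps)I(x)+\log2}{1-\eps/2}\le I(x)-\log G\,.
$$
So $E$ contains at least $G$ times as many eigenvalues as $T$, all within
$\eta'+6\eps$ of each point of $T$.

Treating the boxes in increasing order of their numbers of eigenvalues, we
match the outer eigenvalues of $\bar\va$ to distinct eigenvalues of $\bar\vb$
within $\eta'+6\eps$. The same can be done with the roles exchanged. By the
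Mendelsohn-Dulmage theorem \cite{MD}, the union of the two matchings contains
one which covers the outer eigenvalues of both tuples. The remaining
eigenvalues lie within $2\eps$ of $\bE\xi$ and of $\bE\xi'$, respectively, and
can be matched arbitrarily. Let $W$ map the eigenvectors accordingly.
\end{proof}

\section{Markers and simultaneous diagonalization}

An orthonormal basis of $\bC^d$ gives a faithful representation of $\cA$ on
$\ell^2(\Omega)$, where $\Omega:=\{1,\dots,d\}^{\bZ^\nu}$. We identify local
functions on $\Omega$ with diagonal elements of $\cA_\loc$, and events with
their indicators. Each state induces a probability measure on $\Omega$. A
{\it local measurement} $y$ consists of such a basis and a function $y_0$ of
the spins in some $Q_r$, with values in a finite set $F$. Its translates are
denoted by $y_x$. A positive functional $\omega$ is {\it $y$-classical} if
$\omega([q,C])=0$ for all $C\in\cA$ and all events $q=\{y_x=a\}$.

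A {\it $y$-constraint} in a cube $\Lambda$ is a nonempty set
$\Sigma\subset\{1,\dots,d\}^\Lambda$, membership in which depends only on the
$y_x$ with $x+Q_r\subset\Lambda$ and on the spins within distance $2r$ of
$\Lambda^c$. For a local tuple $\vA$ let $\vA^\Sigma$ be the compression of
$\vA_\Lambda$ to $\ell^2(\Sigma)$, and put
\begin{equation}\label{F-3.1}
f_\vA^\Sigma(t):=\frac1{|\Lambda|}\log\Tr e^{-t\cdot\vA^\Sigma}
=\frac1{|\Lambda|}\max_\rho\{S(\rho)-\rho(t\cdot\vA_\Lambda)\}\,,
\end{equation}
where $\rho$ runs over the states supported in $\ell^2(\Sigma)$. We define
$$
\Delta_y(\vC,\vA):=\limsup_\Lambda\ \sup_{\Sigma,\ t\ne0}
\frac{|f_\vC^\Sigma(t)-f_\vA^\Sigma(t)|}{|t|}\,.
$$

Fix $y$ and a large integer $m$. For $\sigma\in\Omega$, the {\it word} at $x$
is $(y_{x+z}(\sigma))_{z\in Q_m}$. Call $x$ {\it repeated} if its word also
occurs at another site within distance $m^3$. Enumerate $F^{Q_m}$ as
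$w_1,\dots,w_N$, put $U_0:=\bZ^\nu$, and define successively
\begin{align*}
O_j&:=\{x\in U_{j-1}:\text{the word at $x$ is }w_j\},\\
M_j&:=\{x\in O_j:\text{no other point of $O_j$ is within distance }m^3\},\\
U_j&:=U_{j-1}\setminus(M_j+Q_{m^3}).
\end{align*}
The points of $\bigcup_jM_j$ are the {\it markers}. Their mutual distances
exceed $m^3$. Every site of $U:=U_N$ is repeated and belongs to some $O_j$.
We write $u_m$ for the local event $\{0\in U\}$.

Assign each site outside $U$ to the lexicographically first marker within
distance $m^3$. For a marker $z$ consider the cubes $z+m^2n+[0,m^2)^\nu$,
$n\in\bZ^\nu$, all of whose sites are assigned to $z$. If there are at least
$\sqrt m$ of them, they are the {\it tiles} of $z$; otherwise they are
discarded. Removing a boundary layer of width $2m$ from a tile leaves a cube
$\Lambda$, its {\it block}. The sites of the tile within distance $2r$ of
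$\Lambda^c$ form its {\it frame}. The {\it record} of $\sigma$ consists of the
sets $O_j$ and the spins in all frames. It is computed from $\sigma$ by a
translation-covariant rule of finite range.

The configurations with a given record form a {\it fiber}. A fiber is
described by the frame spins and by conditions on single words: for
$x\in U_{j-1}$, the word at $x$ is $w_j$ if and only if $x\in O_j$. A word
which involves a spin of a tile outside its frame involves only spins of that
tile. Therefore, for each block $\Lambda$, the fiber is the product of a
$y$-constraint in $\Lambda$ and a set of configurations on $\Lambda^c$.

The markers have density at most $m^{-3\nu}$. So the sites within $2m^2$ of
the boundary of some $z+Q_{m^3}$, $z$ a marker, have density $O(1/m)$. The
frames also have density $O(1/m)$, and the discarded cubes have density
$O(m^{-1/2})$. Hence, for each finite $X$ and uniformly in $\omega\in\cS$,
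\begin{equation}\label{F-3.2}
\omega(X\text{ lies in $U$, or in one block outside its frame})
\longrightarrow1\qquad(m\to\infty).
\end{equation}

\begin{lemma}\label{L-3.1}
Let $X$ be finite. There are numbers $\eps_m\to0$ such that for every
$\omega\in\cS$ there is a local event $b$ with $\omega(b)\le\eps_m$ and the
following property: two configurations outside $b$ which agree off $X$ have
the same record.
\end{lemma}

\begin{proof}
Choose $c$ with $X+Q_r\subset Q_c$, put $\ell:=\lceil\sqrt m\rceil$, and let
$T\supset Q_c$ be a cube of side $\ell$. Given the values of $y$ outside $T$,
let $\mathcal W\subset F^T$ be the set of completions for which there is a
$v\in Q_{m^3}\setminus\{0\}$ such that $y_z=y_{z+v}$ for all but at most
$2|Q_c|$ sites $z\in T$. A completion is determined by $v$, the exceptional
sites and the values there. So $\log|\mathcal W|=O(\log m)$.

Read a member of $\mathcal W$ in lexicographic order. At each site guess the
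most frequent value among the members of $\mathcal W$ which agree with what
has been read, breaking ties in a fixed way. Call a site a {\it surprise} if
the guess is wrong. As in the halving algorithm \cite{Li}, each surprise at
least halves the number of candidates, so there are $O(\log m)$ surprises.

Let $Z$ be the set of repeated sites, and let $b$ be the union of these events:
\begin{itemize}
\item[(i)] $X$ meets a frame, or $Q_{m+c}$ contains a marker;
\item[(ii)] $0\in(Z+Q_{m+c})\setminus(Z+Q_{m-\ell})$;
\item[(iii)] $y|_T\in\mathcal W$ and $Q_c$ contains a surprise.
\end{itemize}
The first has probability $O(1/m)$. A union of cubes of side at least $m$
meets each coordinate line in segments of length at least $m$. Thickening it
by $\ell+c$, one direction at a time, therefore adds density $O(\ell/m)$. This
bounds the probability of (ii). By translation invariance, the average of the
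probability of (iii) over the positions of $T$ is $O(\ell^{-\nu}\log m)$. We
choose a position for which it is at most this average.

Let $\sigma,\sigma'\notin b$ agree off $X$, so that their $y$-values agree off
$Q_c$. If all the $O_j$ agree, then the records agree by (i). Otherwise take
the first $j$ where they differ, with $x\in O_j(\sigma)\setminus O_j(\sigma')$,
say. Then $x\in Q_{m+c}$. By (i), $x$ is not a marker of $\sigma$, so it is
repeated. By (ii), $T\subset x'+Q_m$ for some repeated site $x'$ of $\sigma$.
Hence $y(\sigma)|_T$ and $y(\sigma')|_T$ are distinct members of the same set
$\mathcal W$. The first site where they differ lies in $Q_c$ and is a surprise
for one of them. This is excluded by (iii).
\end{proof}

Let $\cE$ be the pinching by the fibers, which deletes the matrix elements
between configurations with different records. It maps $\cA_\loc$ into itself.
For $C\in\cA_X$ the lemma gives $(1-b)(C-\cE(C))(1-b)=0$. By the Schwarz
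inequality, for every local event $v$,
\begin{equation}\label{F-3.3}
|\omega(v(C-\cE(C))v)|\le4\|C\|\sqrt{\eps_m}\,,\qquad\omega\in\cS\,.
\end{equation}

\begin{lemma}\label{L-3.2}
Let $\omega_m\in\cS$, and assume that $\omega_m\to\omega$ and
$\omega_m(u_m\,\cdot\,u_m)\to\omega'$ weakly* along a subsequence. Then
$\omega'$ is translation-invariant and $y$-classical, and
$0\le\omega'\le\omega$. If all $\omega_m$ are $y'$-classical for another local
measurement $y'$, in any basis, then so is $\omega'$.
\end{lemma}

\begin{proof}
Invariance follows from $\omega_m(|u_m-\gamma_x(u_m)|)\to0$, see
\eqref{F-3.2}. For $q=\{y_0=a\}$ the event $u_mq$ depends only on the record.
So $\cE$ annihilates $u_m[q,C]u_m=[u_mq,u_mCu_m]$ for local $C$, and
\eqref{F-3.3} gives $\omega'([q,C])=0$.

Fix $X$, and take $b$ from Lemma \ref{L-3.1} for $\omega_m$. Let $\tilde u$ be
the set of configurations which agree off $X$ with a member of
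$u_m\setminus b$. Then $\tilde u$ commutes with $\cA_X$, and $\tilde u=u_m$
outside $b$. Hence $\omega'(C)=\lim\omega_m(\tilde uC)$ for $C\in\cA_X$. This
shows that $\omega'\le\omega$. The last assertion follows too, because
$\tilde u[q,C]=[q,\tilde uC]$ for $q,C\in\cA_X$.
\end{proof}

We now construct automorphisms. The {\it type} $\theta$ of a marker at $0$ with
tiles is the list of its blocks and of their constraints
$\Sigma_1,\dots,\Sigma_n$; here $n\ge\sqrt m$. Let $e_\theta$ be the local
event that $0$ is a marker of type $\theta$, and $|\theta|$ the total volume of
the blocks. By translation invariance,
\begin{equation}\label{F-3.4}
\sum_\theta|\theta|\,\omega(e_\theta)=\omega(0\text{ lies in a block})
\le\omega(1-u_m)\,,\qquad\omega\in\cS\,.
\end{equation}
Choose unitaries $W_\theta$ on $\bigotimes_j\ell^2(\Sigma_j)$. By the product
structure of the fibers,
$W:=1-\sum_\theta e_\theta+\sum_\theta e_\theta W_\theta$ is a local unitary
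which preserves every fiber. Its translates commute, since within a fiber they
act on different tensor factors. So conjugation by the formal product
$\prod_x\gamma_x(W)$ defines an $\alpha_m\in\cG$, as in \cite{SW}.

Write $\simeq$ when the $\|\cdot\|_\gamma$-distance tends to $0$ as
$m\to\infty$. Let $C\in\cA_X^\sa$ with $0\in X$. Let $g$ be the event that $X$
lies in a block, and $u'$ the event $X\subset U$. By \eqref{F-3.2} and
\eqref{F-3.3} we have $C\simeq g\cE(C)+u'\cE(C)$ and $u'\cE(C)\simeq u_mCu_m$.
Translating the marker of the block to the origin shows that $g\cE(C)$ has the
same expectations on $\cS$ as $\sum_\theta e_\theta C^\theta$, where
$C^\theta:=\sum_jC^{\Sigma_j}$. The operator $u'\cE(C)$ is fixed by
$\alpha_m$, because in each fiber it acts outside the blocks. Thus
\begin{equation}\label{F-3.5}
C\simeq\sum_\theta e_\theta C^\theta+u'\cE(C)\,,\qquad
\alpha_m(C)\simeq\sum_\theta e_\theta W_\theta C^\theta W_\theta^*+u'\cE(C)\,.
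\end{equation}

\begin{prop}\label{P-3.3}
For every local measurement $y$ and all local tuples $\vC,\vA$ there are
$\alpha_m\in\cG$ such that, uniformly in $\omega\in\cS$ as $m\to\infty$,
$$
\|\omega(\alpha_m(\vC)-\vA)\|\le\Delta_y(\vC,\vA)\,\omega(1-u_m)
+\|\omega(u_m(\vC-\vA)u_m)\|+o(1)\,.
$$
\end{prop}

\begin{proof}
We may assume that $\|\vA\|,\|\vC\|\le1$. Apply Lemma \ref{L-2.2} to
$\vA^{\Sigma_j}$ and $\vC^{\Sigma_j}$, divided by the volume of a block. Both
this volume and $n$ tend to infinity with $m$, so we get unitaries with
$\|W_\theta\vC^\theta W_\theta^*-\vA^\theta\|
\le(\Delta_y(\vC,\vA)+o(1))|\theta|$. Now use \eqref{F-3.5} and \eqref{F-3.4}.
\end{proof}

\begin{thm}\label{T-3.4}
Fix a basis of $\bC^d$. For every local tuple $\vA$ and every $\eps>0$ there
are $\alpha\in\cG$ and a tuple $\mathbf D$ of diagonal local observables such
that $\|\alpha(\vA)-\mathbf D\|_\gamma<\eps$.
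\end{thm}

\begin{proof}
Take $y_0(\sigma):=\sigma_0$. The record then determines the spins in $U$, so
$u'\cE(A_i)$ is diagonal. By Lemma \ref{L-2.1} we can choose $W_\theta$ so
that $W_\theta\vA^\theta W_\theta^*$ is within $o(1)|\theta|$ of a diagonal
tuple. Again use \eqref{F-3.5} and \eqref{F-3.4}.
\end{proof}

\begin{cor}\label{C-3.5}
Let $H\in\cA_\loc^\sa$, let $\vA$ be a local tuple and let $\eps>0$. There are
local $H'$ and $\vA'$, within $\eps$ of $H$ and $\vA$ in $\|\cdot\|_\gamma$,
such that all translates of $H',A_1',\dots,A_k'$ commute. For every
$\beta\in\bR$ and every maximizer $\ffi$ in \eqref{F-1.2} for $\beta H'$, the
joint distributions of $\vA'_\Lambda/|\Lambda|$ in $\ffi$ satisfy the large
deviation principle with the rate function
$$
I(x)=\inf\{\beta\omega(H')-s(\omega)+P(\beta H'):
\omega\in\cS,\ \omega(\vA')=x\}\,.
$$
\end{cor}

\begin{proof}
Apply Theorem \ref{T-3.4} to $(H,\vA)$ and put
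$(H',\vA'):=\alpha^{-1}(\mathbf D)$. After conjugating by $\alpha$, these
observables are diagonal. Restriction to the diagonal does not decrease the
mean entropy. So $\ffi$ restricts to a classical equilibrium measure, and the
infimum may be taken over invariant measures. The assertion is then the large
deviation principle for classical Gibbs measures \cite[Chapter 15]{Ge}.
\end{proof}

\section{Sparse measurements}

A local measurement $y$ is called {\it $\delta$-sparse} if, for every
sufficiently large cube $\Lambda$, all $y_x$ with $x+Q_r\subset\Lambda$ can be
determined by a decision tree which reads at most $\delta|\Lambda|$ spins of
$\Lambda$. That is, the spins are read one at a time, and the next site may
depend on the values already seen.

\begin{lemma}\label{L-4.1}
Let $\omega\in\cS$. For Haar almost every basis of $\bC^d$ and every
$\delta\in(0,1)$ there is a local event $q$ such that
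\begin{itemize}
\item[\rm(a)] for every site $z$ the measurement
$y_0(\sigma):=q(\sigma)\sigma_z$ is $\delta$-sparse, and hence so is $y_0:=q$;
\item[\rm(b)] the process $(\gamma_x(q))_x$ has positive entropy in $\psi$,
for a set of ergodic states $\psi$ of $\mu_\omega$-measure greater than
$1-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h(\psi)$ be the entropy per site of the measure induced by $\psi$ on
$\Omega$. By the entropic uncertainty relation \cite{MU}, the values of
$h(\psi)$ for two bases $(b_i)$, $(b_j')$ have sum at least
$-2\log\max_{i,j}|\langle b_i,b_j'\rangle|$. So for each $\psi$ the bases with
$h(\psi)=0$ form a null set. By Fubini's theorem, almost every basis has
$h(\psi)>0$ for $\mu_\omega$-almost all $\psi$. Fix such a basis, and an
$h>0$ with $\mu_\omega\{h(\psi)\ge h\}>1-\delta/2$.

Let $p\ge d$ be a prime and $a$ a large integer. Put $m:=a^4$,
$s:=\lceil\log^2m\rceil$ and
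$$
\Pi:=\{0\le n<2m:\ a\text{ divides }n\ \text{ or }\ (n\bmod a^2)<a\}\,,
$$
so that $|\Pi|\le4m/a$. We regard $\bZ$ as the first axis of $\bZ^\nu$. For
$v_1,\dots,v_s\in\bZ^\nu$ and $w\in\bZ_p^\Pi$ define
$$
\zeta_x:=\sum_{i=1}^s\sigma_{x+v_i}\pmod p\,,\qquad
q:=\{\zeta_n=w_n\text{ for all }n\in\Pi\}\,.
$$
We draw $w$ uniformly, and the $v_i$ independently and uniformly from a large
cube $V$.

For (a) we use duels between overlapping occurrences, as in string matching
\cite{Vi}. For $1\le j\le m$ put
$C_j:=\{0\le n<m:n,n+j\in\Pi,\ w_n\ne w_{n+j}\}$. At least $a^2$ of these $n$
have $n,n+j\in\Pi$, and the events $w_n\ne w_{n+j}$ are independent. So all
$|C_j|\ge a^2/4$ with probability tending to $1$ as $a\to\infty$. For such a
$w$ there is an $m$-periodic set $R\subset\bZ$ of density at most $2/a$ which
meets every translate of every $C_j$. Indeed, if each residue is included with
probability $1/a$, then each of the $m^2$ conditions fails with probability at
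most $e^{-a/4}$.

Now read all $\zeta_x$ which are determined by spins in $\Lambda$ and for
which the first coordinate of $x$ is in $R$. Among the possible occurrences of
$q$ inside $\Lambda$, two on the same line within distance $m$ cannot both be
consistent with these values. For each surviving position read the at most
$s|\Pi|+1$ spins which determine $y_x$. In total $O(s/a)|\Lambda|$ spins are
read. This proves (a) for large $a$, whatever the $v_i$ are.

For (b) let $\psi$ be ergodic with $h(\psi)\ge h$, and let $\cZ$ be the Pinsker
algebra (the largest factor of zero entropy) of the induced measure. We use
two facts of entropy theory, see \cite{GTW,KL}. First, the entropy of a spin
given its lexicographic past and $\cZ$ equals $h(\psi)$. Second, the system is
relatively weakly mixing over $\cZ$, i.e., its relatively independent square is
ergodic. If $f$ is bounded and $\bE(f|\cZ)=0$, the mean ergodic theorem in
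this square shows that the average of $\|\bE(\gamma_v(f)g|\cZ)\|_2^2$ over
$v\in V$ tends to $0$, uniformly in $|g|\le1$. Apply this to one $v_i$ at a
time. It follows that, given $\cZ$, the $s$ strings $\sigma|_{\Pi+v_i}$ are
independent up to an error in total variation whose mean tends to $0$ as $V$
grows.

For $n\in\Pi$ and a nontrivial character $\chi$ of $\bZ_p$ put
$$
\phi_{n,\chi}:=\bE\Bigl(\bigl|\bE\bigl(\chi(\sigma_n)\mid
\cZ,\ \sigma|_{\Pi\cap[0,n)}\bigr)\bigr|\Bigm|\cZ\Bigr).
$$
The inner conditional law of $\sigma_n$ has expected entropy at least $h$.
Since $p$ is prime, only point masses have a nontrivial Fourier coefficient of
modulus $1$. By compactness, $\bE\phi_{n,\chi}\le1-c$ with $c=c(h,p)>0$. For
conditionally independent strings, reveal their symbols in increasing order of
$n$. Then the total variation distance between the law of $\zeta|_\Pi$ given
$\cZ$ and the uniform law is at most
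$\sum_{n,\chi}\prod_i\gamma_{v_i}(\phi_{n,\chi})$. By the mean ergodic theorem,
the mean of this distance for the actual strings therefore has upper limit at
most $2mp(1-c)^s$ as $V$ grows.

If the process $(\gamma_x(q))_x$ has zero entropy, then $\bE(q|\cZ)\in\{0,1\}$
almost surely. For each conditional law, the fraction of $w$ having
probability $0$ is at most its distance from the uniform law, and at most one
$w$ has probability $1$. So the probability over $(v,w)$ of zero entropy has
upper limit at most $2mp(1-c)^s+p^{-|\Pi|}$, which tends to $0$ as
$a\to\infty$. Integrate over $\psi$, taking first $a$ and then $V$ large. By
Fatou's lemma and Fubini's theorem, some $(v,w)$ satisfies both (a) and (b).
\end{proof}

\begin{lemma}\label{L-4.2}
Let $\delta>0$. If $\omega\in\cS$ is $y$-classical for every $\delta$-sparse
$y$, then $\omega=\tau$.
\end{lemma}

\begin{proof}
Take a basis as in Lemma \ref{L-4.1}, and the event $q$ for some
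$\delta'<\min\{\delta,1\}$. Let $e=\{\sigma_0=i\}$ and $C\in\cA_\loc$. By (a),
each $\gamma_x(q)e$ is in the centralizer of $\omega$. Taking its commutator
with $C\gamma_{x'}([e,C]^*)$ we get
$$
\omega\bigl(\gamma_x(q)\,[e,C]\,\gamma_{x'}([e,C]^*)\bigr)=0
$$
whenever $0,x,x'$ are far apart. Averaging over $x$ and $x'$ gives
$$
\int\psi(q)\,|\psi([e,C])|^2\,d\mu_\omega(\psi)=0\,.
$$
By (b), $|\omega([e,C])|\le2\delta'\|C\|$. As $\delta'$ is arbitrary, $e$ is in
the centralizer. These projections span $\cA_{\{0\}}$ as the basis varies. The
centralizer is a translation-invariant $C^*$-algebra, so $\omega$ is tracial.
\end{proof}

\section{Classification by the free energy density}

We first estimate $\Delta_y$ for sparse $y$. It is essential that $\delta$
does not depend on $\vC$ in the next two lemmas, because the range of $\vC$
will grow during the proof of the theorem.

\begin{lemma}\label{L-5.1}
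For every local tuple $\vA$ and $\eps>0$ there is a $\delta>0$ with the
following property. Let $y$ be $\delta$-sparse, and let $\vC$ be a local tuple
with $P(t\cdot\vC)\le P(t\cdot\vA)+\eta|t|$ for all $t$. Then, for all
$y$-constraints $\Sigma$ in sufficiently large cubes and all $t$,
$$
f_\vC^\Sigma(t)-f_\vA^\Sigma(t)\le(\eta+\eps)|t|\,.
$$
\end{lemma}

\begin{proof}
By \eqref{F-3.1} we have $f_\vC^\Sigma(t)\le P(t\cdot\vC)+o(1)|t|$, and
likewise for $\vA$. Take $\sigma\in\Sigma$. Let $D$ consist of the sites read
by the decision tree on $\sigma$ and of those within $2r$ of $\Lambda^c$. Then
$|D|\le2\delta|\Lambda|$ for large $\Lambda$, and $\Sigma$ contains every
configuration agreeing with $\sigma$ on $D$. In \eqref{F-3.1} use the pure
state $\sigma|_D$, tensored with the restriction to $\Lambda\setminus D$ of
the Gibbs state of $t\cdot\vA_\Lambda$. This gives
$$
f_\vA^\Sigma(t)\ge P(t\cdot\vA)-K\delta(1+|t|)-o(1)|t|\,,
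$$
where $K$ depends only on $\vA$ and $d$. For any fixed $t_0>0$, the assertion
follows for $|t|\ge t_0$ when $\delta$ is small.

Let $t=\lambda t'$ with $|t'|=t_0$ and $0<\lambda<1$. Both functions are convex
and have the same value $f(0)\ge P(0)-K\delta$ at $0$. Hence
\begin{align*}
f_\vC^\Sigma(t)-f_\vA^\Sigma(t)
&\le\lambda\bigl(f_\vC^\Sigma(t')+f_\vA^\Sigma(-t')-2f(0)\bigr)\\
&\le\lambda\bigl(\eta t_0+P(t'\cdot\vA)+P(-t'\cdot\vA)-2P(0)
+2K\delta+o(1)\bigr).
\end{align*}
By differentiability at $0$ we can choose $t_0$ so that the second difference
of $P$ is at most $\eps t_0/2$. Then we choose $\delta$.
\end{proof}

\begin{lemma}\label{L-5.2}
Let $y^0$ be a nonconstant local measurement, and $u_m^0$ the events
associated with it in Section 3. There is a $\delta>0$, depending only on
$y^0$, with the following property. Let $y$ be $\delta$-sparse, $\vA$ a local
tuple, $K\ge0$ and $\eps>0$, and let $m$ be sufficiently large in terms of
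these data. If a local tuple $\vC$ satisfies
$$
\|\omega(\vC-\vA)\|\le\eta+K\omega(u_m^0)\,,\qquad\omega\in\cS\,,
$$
then, for all $y$-constraints $\Sigma$ in sufficiently large cubes and all $t$,
$$
f_\vA^\Sigma(t)-f_\vC^\Sigma(t)\le(\eta+\eps)|t|\,.
$$
\end{lemma}

\begin{proof}
Let $r_0$ and $r$ be the ranges of $y^0$ and $y$, and put $D_z:=z+Q_{m+r_0}$.
Consider a state which is the product of the trace on $D_z$ and any state
outside. We claim that in this state $z$ is repeated for $y^0$ with probability
at most $|Q_{m^3}|e^{-\kappa|D_z|}$ for large $m$, where $\kappa>0$ depends
only on $y^0$. Fix $v\ne0$ and $x\in z+Q_{m-2r_0}$. A nonconstant local
function differs from each of its other translates. So, given the spins outside
$x+Q_{3r_0}$, the event $y_x^0=y_{x+v}^0$ has probability at most
$1-d^{-|Q_{3r_0}|}$; consider separately $v\in Q_{2r_0}$ and
$v\notin Q_{2r_0}$. We can select a fixed fraction of the sites $x$ so that
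the sets $(x+Q_{3r_0})\cup(x+v+Q_{r_0})$ are disjoint. Multiplying the bounds
and summing over $v$ proves the claim. Choose $\delta$ with
$2\delta\log d<\kappa$.

Let $\rho$ be the maximizer in \eqref{F-3.1} for $f_\vA^\Sigma(t)$. For every
$z\in m^2\bZ^\nu$ with $D_z+Q_{2r}\subset\Lambda$ do the following. Measure
the spins of $D_z+Q_{2r}$ in the basis of $y$. Then replace the configuration
in $D_z$ by a uniformly chosen one among those which leave all $y_x$
unchanged. These channels are unital and act on disjoint cubes. The resulting
state $\rho'$ is supported in $\ell^2(\Sigma)$, and
\begin{equation}\label{F-5.1}
S(\rho')\ge S(\rho)\,,\qquad
\|\rho'(\vA_\Lambda)-\rho(\vA_\Lambda)\|=O(1/m)|\Lambda|\,.
\end{equation}

By sparseness in the cube $D_z+Q_{2r}$, each uniform choice is made among at
least $d^{(1-2\delta)|D_z|}$ configurations. Therefore
$$
\rho'\le d^{2\delta|D_z|}\,\tau|_{\cA_{D_z}}\otimes
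\rho'|_{\cA_{\Lambda\setminus D_z}}\,.
$$
This inequality does not refer to a basis. By the claim, each such $z$ away
from the boundary of $\Lambda$ is repeated for $y^0$ with $\rho'$-probability
$O(1/m)$. Now consider the set $U$ of $y^0$. A site of $U$ in
$z+[0,m^2)^\nu$ either has $z\in U$, so that $z$ is repeated, or lies within
$m^2$ of the boundary of $z'+Q_{m^3}$ for a marker $z'$. Hence
$\rho'((u_m^0)_\Lambda)\le O(1/m)|\Lambda|+o(|\Lambda|)$. The assumption gives
$$
\pm(C_i-A_i)_\Lambda\le\eta|\Lambda|+K(u_m^0)_\Lambda+o(|\Lambda|)\,.
$$
Using $\rho'$ in \eqref{F-3.1} for $\vC$, together with \eqref{F-5.1}, we get
$f_\vC^\Sigma(t)\ge f_\vA^\Sigma(t)-(\eta+O(1/m)+o(1))|t|$. The constant in
$O(1/m)$ does not depend on $\vC$.
\end{proof}

\begin{thm}\label{T-5.3}
For all local tuples $\vA$ and $\vB$,
$$
\inf_{\alpha\in\cG}\|\alpha(\vB)-\vA\|_\gamma
=\sup_{t\ne0}\frac{|P(t\cdot\vB)-P(t\cdot\vA)|}{|t|}\,.
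$$
\end{thm}

\begin{proof}
Let $\eta$ be the right-hand side. The left-hand side is at least $\eta$, since
$\cG$ preserves $P$ and $|P(A)-P(A')|\le\|A-A'\|_\gamma$.

For the converse fix $\eps>0$ and put $K:=\|\vB-\vA\|$. Let $\delta_0$ be
small enough for Lemma \ref{L-5.1}, applied both to $\vA$ and to $\vB$. By
Lemma \ref{L-4.1} there is a nonconstant $\delta_0$-sparse measurement $y^0$.
Then $\Delta_{y^0}(\vB,\vA)\le\eta+\eps$. Take $\delta\le\delta_0$ as in Lemma
\ref{L-5.2} for $y^0$.

Differentiation at $t=0$ gives $\|\tau(\vB-\vA)\|\le\eta$. By Lemma
\ref{L-4.2} and weak* compactness, there are $\delta$-sparse measurements
$y^1,\dots,y^J$, $J\ge1$, such that
\begin{equation}\label{F-5.2}
\|\omega(\vB-\vA)\|\le\eta+\eps
\end{equation}
for every $\omega\in\cS$ which is classical for all of them.

Put $\eta_j:=\eta+2\eps+2j\eps/J$. We will find an integer $m_0$ and tuples
$\vC^0,\dots,\vC^J$ in the $\cG$-orbit of $\vB$ such that
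\begin{itemize}
\item[(a$_j$)] $\|\omega(\vC^j-\vA)\|\le\eta_j+K\omega(u^0_{m_0})$ for all
$\omega\in\cS$;
\item[(b$_j$)] $\|\omega(\vC^j-\vA)\|\le\eta_j$ for all $\omega\in\cS$ which
are classical for $y^{j+1},\dots,y^J$.
\end{itemize}
Then (b$_J$) says that $\|\vC^J-\vA\|_\gamma\le\eta+4\eps$, which proves the
theorem.

Apply Proposition \ref{P-3.3} to $y^0,\vB,\vA$. For large $m$ it gives (a$_0$)
for $\alpha_m(\vB)$, with $m_0=m$. Suppose that (b$_0$) fails for
$\alpha_m(\vB)$ at states $\omega_m$, for infinitely many $m$. Pass to a
subsequence as in Lemma \ref{L-3.2}. The limit $\omega'$ is a multiple of an
invariant state which is classical for $y^1,\dots,y^J$. By \eqref{F-5.2},
$$
\limsup_m\|\omega_m(\alpha_m(\vB)-\vA)\|
\le(\eta+\eps)(1-\omega'(1))+\|\omega'(\vB-\vA)\|\le\eta+\eps\,,
$$
a contradiction. So we can fix $m_0$ so large that $\vC^0:=\alpha_{m_0}(\vB)$
satisfies (a$_0$) and (b$_0$), and that Lemma \ref{L-5.2} applies to each of
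$y^1,\dots,y^J$ with $\eps/J$ in place of $\eps$.

Assume that $\vC^{j-1}$ has been found. It has the same pressure function as
$\vB$. By Lemma \ref{L-5.1}, and by Lemma \ref{L-5.2} with (a$_{j-1}$),
$$
\Delta_{y^j}(\vC^{j-1},\vA)\le\eta_{j-1}+\eps/J\,.
$$
Apply Proposition \ref{P-3.3} to $y^j,\vC^{j-1},\vA$. For any sequence
$\omega_m\in\cS$ with limits $\omega,\omega'$ as in Lemma \ref{L-3.2},
$$
\limsup_m\|\omega_m(\alpha_m(\vC^{j-1})-\vA)\|
\le(\eta_{j-1}+\eps/J)(1-\omega'(1))+\|\omega'(\vC^{j-1}-\vA)\|\,.
$$
By (a$_{j-1}$) and $\omega'\le\omega$, the last term is at most
$\eta_{j-1}\omega'(1)+K\omega(u^0_{m_0})$. If the $\omega_m$ are classical for
$y^{j+1},\dots,y^J$, then $\omega'$ is classical for $y^j,\dots,y^J$. In this
case the last term is at most $\eta_{j-1}\omega'(1)$, by (b$_{j-1}$). Since
$\eta_{j-1}+\eps/J<\eta_j$, neither (a$_j$) nor (b$_j$) can fail for
$\alpha_m(\vC^{j-1})$ for infinitely many $m$. We put
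$\vC^j:=\alpha_m(\vC^{j-1})$ with $m$ large.
\end{proof}

The theorem has a dual form, which identifies the transformations of invariant
states that local automorphisms can achieve.

\begin{cor}\label{C-5.4}
For a weakly* continuous affine map $T:\cS\to\cS$ the following are equivalent.
\begin{itemize}
\item[\rm(1)] There are $\alpha_n\in\cG$ such that
$\omega(\alpha_n(B))\to(T\omega)(B)$ uniformly in $\omega\in\cS$, for every
$B\in\cA$.
\item[\rm(2)] $T$ is onto, and $s(\psi)=\max\{s(\omega):T\omega=\psi\}$ for
all $\psi\in\cS$.
\end{itemize}
In particular, {\rm(1)} holds for every affine homeomorphism which preserves
the mean entropy.
\end{cor}

\begin{proof}
The maximum in (2), taken to be $-\infty$ outside the range of $T$, is concave
and upper semicontinuous in $\psi$. So by duality (2) is equivalent to
\begin{equation}\label{F-5.3}
\max\{s(\omega)-(T\omega)(B):\omega\in\cS\}=P(B)\,,\qquad B\in\cA_\loc^\sa\,.
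\end{equation}
This follows from (1), since $P(\alpha_n(B))=P(B)$. Conversely, let $\vB$ be a
local tuple. A continuous affine function on $\cS$ is a uniform limit of
expectations of local observables. So there is a local $\vA$ with
$\|\omega(\vA)-(T\omega)(\vB)\|\le\eps$ on $\cS$. By \eqref{F-5.3},
$|P(t\cdot\vA)-P(t\cdot\vB)|\le\eps|t|$. Theorem \ref{T-5.3} gives an $\alpha$
with $\|\omega(\alpha(\vB))-(T\omega)(\vB)\|\le3\eps$ on $\cS$. Since $\cA$ is
separable, (1) follows.
\end{proof}

\begin{remark}\label{R-5.5}{\rm
Transposition and the reflections of the lattice preserve the mean entropy.
So on invariant states they are limits of local automorphisms, although
transposition is not completely positive. For another example let $d=2$,
$\nu=1$, $A=\sigma_0^z$ and $B=\sigma_0^z\sigma_1^z$. Both pressure functions
equal $\log(2\cosh t)$, so the infimum in Theorem \ref{T-5.3} is $0$. It is not
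attained, because one invariant state maximizes $A$ while two ergodic states
maximize $B$. The theorem also fails for classical reversible cellular
automata. These permute the two constant configurations, so for them the
distance in this example is $2$.
}\end{remark}

\section{Free energy densities of Gibbs and finitely correlated states}

In this section $\nu=1$, and $\ffi\in\cS$ has the upper factorization property
\begin{equation}\label{F-6.1}
\ffi\le\lambda\,\ffi|_{\cA_{(-\infty,0]}}\otimes\ffi|_{\cA_{[1,\infty)}}
\end{equation}
for some $\lambda\ge1$. Gibbs states of finite range and finitely correlated
states have this property \cite[Lemma 4.2 and Proposition 4.4]{HMO}. It implies
that the limit \eqref{F-1.6} exists \cite[Theorem 5.1]{HMO}. It also implies
that the limit \eqref{F-1.5} exists and extends to a convex Lipschitz function
on $\cA^\sa$, and that the mean relative entropy
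$S_M(\omega,\ffi):=\lim_nn^{-1}S(\omega_n,\ffi_n)$ exists and is affine and
lower semicontinuous on $\cS$. These are \cite[Propositions 4.2 and 4.3]{HMOP},
whose proofs use only \eqref{F-6.1}. For singular $D(\ffi_n)$, the trace in
\eqref{F-1.5} is the limit of that for $D(\ffi_n)+\zeta1$ as $\zeta\searrow0$.
The Golden-Thompson inequality gives $p_\ffi\le\tilde p_\ffi$.

The variational expression needs only a block argument.

\begin{prop}\label{P-6.1}
For $B\in\cA^\sa$ and $\omega\in\cS$,
\begin{align*}
p_\ffi(B)&=\max\{-\psi(B)-S_M(\psi,\ffi):\psi\in\cS\}\,,\\
S_M(\omega,\ffi)&=\sup\{-\omega(A)-p_\ffi(A):A\in\cA_\loc^\sa\}\,.
\end{align*}
\end{prop}

\begin{proof}
We may assume that $B$ is local. The logarithm in \eqref{F-1.5} is the maximum
of $-\rho(B_{[1,n]})-S(\rho,\ffi_n)$ over the states $\rho$ of $\cA_{[1,n]}$.
This gives $\ge$ in the first formula. Let $\rho_n$ be maximizers, and let
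$\psi\in\cS$ be a limit of their spatial averages along a subsequence. For any
family of disjoint intervals $I\subset[1,n]$ of length $\ell$, \eqref{F-6.1}
and the monotonicity and superadditivity of relative entropy \cite{OP} give
$$
S(\rho_n,\ffi_n)\ge\sum_I\bigl(S(\rho_n|_{\cA_I},\ffi|_{\cA_I})
-\log\lambda\bigr).
$$
Average over the $\ell$ periodic families of adjacent intervals. By convexity
and lower semicontinuity, the lower limit of $n^{-1}S(\rho_n,\ffi_n)$ along
the subsequence is at least $\ell^{-1}(S(\psi_\ell,\ffi_\ell)-\log\lambda)$.
Letting $\ell\to\infty$ gives $p_\ffi(B)\le-\psi(B)-S_M(\psi,\ffi)$. The second
formula follows by duality.
\end{proof}

The next lemma combines sparse markers with the pinching method of
\cite{HP,Ha}. We use the inequality $E(G)\ge G/N$, valid for $G\ge0$ and a
pinching $E$ by $N$ projections.

\begin{lemma}\label{L-6.2}
For every $\omega\in\cS$, $B\in\cA_\loc^\sa$ and $\eps>0$ there is an
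$A\in\cA_\loc^\sa$, all of whose translates commute, such that
$$
\omega(A)\le\omega(B)+15\eps\,,\qquad\tilde p_\ffi(A)\le p_\ffi(B)+3\eps\,.
$$
\end{lemma}

\begin{proof}
We may assume that $p_\ffi(B)=0$ and $B\in\cA_{[0,b]}$. Choose $\ell$ large
and then $\zeta>0$ small, so that $b\|B\|\le\eps\ell$ and
$\theta:=\lambda(D(\ffi_\ell)+\zeta1)$ satisfies
$\Tr\exp(\log\theta-B_{[1,\ell]})\le e^{\eps\ell}$. For a multiple $L$ of
$\ell$ put $\Theta:=\theta^{\otimes L/\ell}$ and
$G:=\exp(\log\Theta-B_{[1,L]})$. Then
$$
\lambda D(\ffi_L)\le\Theta\,,\qquad\Tr G\le e^{2\eps L}\,.
$$
Let $\kappa:=\|\theta\|\,\|\theta^{-1}\|$. Choose $\delta\in(0,1)$ with
$2\delta\log(\kappa d)\le\eps$ and $\delta(b+1)\|B\|\le\eps$. Take $q$ from
Lemma \ref{L-4.1}, with range $r$, and let $L$ be large.

Extend the decision tree for $q$ on $[1,L]$ so that it also reads the first
and last $2r$ spins. It reads at most $2\delta L$ spins, so it has at most
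$d^{2\delta L}$ leaves. Let $e_a$ be the corresponding projections. Each $e_a$
acts on at most $2\delta L$ factors of $\Theta$, whence
$e_a\Theta e_a\le\kappa^{2\delta L}\Theta$. Thus
$$
\bar\Theta:=\sum_ae_a\Theta e_a\le e^{\eps L}\Theta\,.
$$
The operator $\hat\Theta:=\exp\lceil\log\bar\Theta\rceil$ has $O(L)$ distinct
eigenvalues, and $\bar\Theta\le\hat\Theta\le e\bar\Theta$. Let $E$ be the
pinching by the joint spectral projections of $\hat\Theta$ and the $e_a$, of
which there are $O(Le^{\eps L})$. Put $K:=\log\hat\Theta-\log E(G)$. The
pinching inequality and the operator monotonicity of the logarithm give
\begin{equation}\label{F-6.2}
K\le B_{[1,L]}+3\eps L\,.
\end{equation}
Since $K$ commutes with the $e_a$,
\begin{equation}\label{F-6.3}
\lambda\ffi(e^{-K})\le\Tr\Theta e^{-K}=\Tr\bar\Theta e^{-K}
\le\Tr\hat\Theta e^{-K}=\Tr G\le e^{2\eps L}\,.
\end{equation}
Moreover $K$ commutes with every $\gamma_x(q)$, because this event is
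determined by the leaf and the spins outside $[1,L]$.

By Lemma \ref{L-4.1}\,(b), the sequence $(\gamma_x(q))_x$ is not periodic with
$\omega$-probability greater than $1-\delta$. Apply the Rokhlin lemma to the
aperiodic part. Approximate the base of the tower by a cylinder set, and remove
from it its next $L-1$ translates. We get an event $c$, depending on finitely
many $\gamma_x(q)$, such that $c\gamma_j(c)=0$ for $0<j<L$ and
$1-2\delta\le L\omega(c)\le1$. Put $A:=cK$. Its translates commute: at
distances below $L$ their product is $0$, and at larger distances the
translates of $K$ have disjoint supports.

Decomposing according to the set $S$ of those $x$ for which $\gamma_x(c)=1$,
we have
$$
\exp\Bigl(-\sum_{x=1}^n\gamma_x(A)\Bigr)
\le\sum_S\prod_{x\in S}\gamma_x(e^{-K})\,,
$$
where $S\subset[1,n]$ has gaps at least $L$. There are at most $(L+1)^{n/L+1}$
such sets. By \eqref{F-6.1} and \eqref{F-6.3}, each term has
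$\ffi$-expectation at most $e^{2\eps(n+L)}$. Hence
$\tilde p_\ffi(A)\le2\eps+L^{-1}\log(L+1)\le3\eps$.

It remains to estimate $\omega(A)$. Let $B'$ be the pinching of $B$ by all
translates of $q$. For $1\le x\le L-b$ let $g_x$ be the event that the tree
reads a site of $[x,x+b]$. It commutes with $\cA_{[x,x+b]}$. Outside $g_x$, a
change of the spins in $[x,x+b]$ changes no translate of $q$. So
$\gamma_x(B-B')$ is supported in $g_x$, and
$$
\pm\sum_{x=1}^{L-b}\gamma_x(B-B')\le2\|B\|\sum_xg_x\le4\eps L\,.
$$
In particular $|\omega(B-B')|\le5\eps$. The projection
$\bar c:=\sum_{x=1}^{L-b}\gamma_{-x}(c)$ commutes with $B'$, and
$\omega(\bar c)\ge1-3\delta$. From \eqref{F-6.2} we conclude that
$$
\omega(A)\le\omega(cB_{[1,L]}c)+3\eps\le\omega(\bar cB')+7\eps
\le\omega(B')+10\eps\le\omega(B)+15\eps\,,
$$
as required.
\end{proof}

\begin{thm}\label{T-6.3}
Let $\ffi$ satisfy \eqref{F-6.1}; for instance, let $\ffi$ be a Gibbs state of
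finite range or a finitely correlated state. Then for every $\omega\in\cS$,
$$
S_M(\omega,\ffi)=\sup\{-\omega(A)-\tilde p_\ffi(A):A\in\cA_\loc^\sa\}\,,
$$
and the supremum may be restricted to observables with commuting translates.
Moreover, $p_\ffi$ is the largest lower semicontinuous convex function on
$\cA^\sa$ which is at most $\tilde p_\ffi$ on $\cA_\loc^\sa$.
\end{thm}

\begin{proof}
The formula follows from Proposition \ref{P-6.1}, Lemma \ref{L-6.2} and
$p_\ffi\le\tilde p_\ffi$. For the last assertion it is enough to consider a
continuous affine function $A\mapsto-f(A)-c$ which is at most $\tilde p_\ffi$
on $\cA_\loc^\sa$. Since $\tilde p_\ffi(A)\le\max_{\omega\in\cS}(-\omega(A))$,
scaling shows that $-f(A)$ is bounded by the same maximum. So $f\in\cS$ by the
separation theorem. The formula now gives $c\ge S_M(f,\ffi)$, and Proposition
\ref{P-6.1} gives $-f-c\le p_\ffi$.
\end{proof}

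\section{Concluding remarks}

The automorphisms constructed here are dynamical. In Section 3 write
$W=e^{iH}$, where $H$ is a self-adjoint function of $W$. The translates of $H$
commute, and $\alpha_m$ is the evolution over unit time for the interaction
generated by $H$. So in Theorems \ref{T-3.4} and \ref{T-5.3} and in Corollary
\ref{C-5.4} it is enough to use finitely many successive evolutions under
translation-invariant commuting interactions of finite range. We have no useful
bound on their range in terms of the error.

All approximations are made in the energy per site. This controls free energy
densities, including those with a mean field perturbation. It does not control
spectral gaps or the number of ground states, as Remark \ref{R-5.5} illustrates
for the latter. Nor does it control $\tilde p_\ffi$. In particular, Corollary
\ref{C-3.5} gives a large deviation principle for a dense set of Hamiltonians
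and observables, and makes no assertion about the original ones. Section 6 is
restricted to spin chains because it relies on \eqref{F-6.1}. In higher
dimensions even weak forms of the comparison between an equilibrium state and
the local Gibbs states can fail \cite{Pe,We}.

\end{document}
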